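# The hyperbolic plane embeds isometrically in $\mathbb R^4$, and hyperbolic $n$-space immerses in $\mathbb R^{2n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth isometric embedding of the complete hyperbolic plane in $\mathbb R^4$, and a smooth isometric immersion of $\mathbb H^n$ in $\mathbb R^{2n}$ for every $n\ge2$. The best previous dimensions were $6$ and $4n-4$. The construction resembles a thin flat tube that fits Ferapontov's description of surfaces with flat normal bundle.

## 1. Results

All maps are $C^\infty$. An embedding is an immersion that is a homeomorphism onto its image.

**What was known.**

- *Lower bounds.* There is no isometric immersion $\mathbb H^2\to\mathbb R^3$ (Hilbert [Hi]), and no local isometric immersion $\mathbb H^n\to\mathbb R^{2n-2}$ (Cartan [C]).
- *Embeddings.* Blanuša [Bl] embedded $\mathbb H^2$ in $\mathbb R^6$ in 1955. Henke and Nettekoven [HN] embedded $\mathbb H^n$ in $\mathbb R^{6n-6}$. Even the existence of an injective isometric immersion $\mathbb H^2\to\mathbb R^5$ is listed as open in [MV], and I know of no later solution.
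- *Immersions.* Rozendorn [R] immersed $\mathbb H^2$ in $\mathbb R^5$, and Henke [He] immersed $\mathbb H^n$ in $\mathbb R^{4n-3}$. Azov announced $4n-4$ for $n>2$ (see [MV]). In 2026 OpenAI [O] proved that every closed surface immerses isometrically in $\mathbb R^4$. This gives an infinite-to-one immersion $\mathbb H^2\to\mathbb R^4$ and, by the diagonal map below, $\mathbb H^n\to\mathbb R^{4n-4}$.

**What is new.**

**Theorem 1.** *The hyperbolic plane has an isometric embedding in $\mathbb R^4$. The image can be taken to be a closed submanifold of an arbitrarily small convex open set.*

**Theorem 2.** *For every $n\ge2$ there is an isometric immersion of*
$$\mathbb H^n=\Big(\mathbb R^n,\ dr^2+e^{2r}\sum_{j=1}^{n-1}d\tau_j^2\Big)$$
*into an arbitrarily small ball in $\mathbb R^{2n}$. It is $2\pi$-periodic in each $\tau_j$.*

The dimension in Theorem 1 is optimal by Hilbert's theorem. Theorem 1 also lowers the embedding dimension of $\mathbb H^n$ from $6n-6$ to $4n-4$. Indeed, the familiar diagonal map $(r,\tau)\mapsto((r,\tau_j))_j$ embeds $\mathbb H^n$ isometrically in the product of the rescaled hyperbolic planes with metrics $dr^2/(n-1)+e^{2r}d\tau_j^2$.

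The dimension in Theorem 2 is optimal in two senses.

- A complete hyperbolic $n$-manifold has no bounded isometric immersion in $\mathbb R^{2n-1}$ (Jorge–Koutroufiotis [JK]).
- Isometric immersions of hyperbolic $n$-manifolds in $\mathbb R^{2n-1}$ have flat normal bundle [C], which is impossible for a complete one that is not simply connected (Nikolayevsky [Ni]). Hence the least immersion dimension of $\mathbb H^n/(2\pi\mathbb Z)^{n-1}$ is exactly $2n$.

For $\mathbb H^n$ itself the least immersion dimension is now $2n-1$ or $2n$. The conjecture that $2n-1$ is impossible for $n\ge3$ (see [DOV]) is not settled here.

**Notation.** We write $\mathbb T=\mathbb R/2\pi\mathbb Z$, and $|df|^2$ for the metric induced by $f$. Subscripts $r,\tau,\theta,y$ denote derivatives. Subscripts $1,2$ on tensors denote components with respect to $dr,d\tau$.

## 2. A flat analogue

Ferapontov [F] encodes a surface with flat normal bundle in a sphere by the matrix $W$ formed by its position vector and parallel normals. Thus $W^tW=\mathrm{Id}$ and $W^tdW=0$. His key point is that, once such a Gauss image is fixed, further surfaces are recovered from it by *linear* equations and quadratures.

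This is related to flat isometric immersions. For a $4\times2$ matrix $W$ of this kind, the equation $df=W\,du$ is linear in $(f,u)$, and each solution satisfies $|df|^2=|du|^2$.

Let $\Gamma(s)$ be a curve in $\mathbb R^4$ with unit tangent $T=\Gamma'$ and $T'\neq0$. Let $n_1,n_2$ be parallel orthonormal normals of the spherical curve $T$, so that $n_j'=-\lambda_jT'$. Put
$$\mathbf n=n_1\sin\theta-n_2\cos\theta,\qquad \lambda=\lambda_1\sin\theta-\lambda_2\cos\theta .$$
Then $W=(T,\mathbf n_\theta)$ satisfies Ferapontov's equations. For constant $\rho$ we have the solution
$$f=\Gamma+\rho(\mathbf n+\lambda T),\qquad df=T\,d(s+\rho\lambda)+\mathbf n_\theta\,d(\rho\theta).$$
So $\Gamma$ is the core of an arbitrarily thin, exactly flat tube, around which an infinitely long strip is wound.

Theorem 3 is similar, but lets the core move and lengthen while the strip winds. The displacement still lies, to leading order, in the normal plane of the Gauss image $T$. The requirement that the frame be parallel is analogous to equation (3) below.

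I use several known ideas. Adding a rank-one form to a metric by fast oscillation goes back to Nash [Na]; see also Poznyak [P] and Gromov [G]. A velocity loop in the same plane, followed by a finite expansion and an exact correction, is used in [O]. Changing frequencies is Blanuša's device. Section 3.4 is a standard Nash–Moser iteration in the style of [SR], and equation (10) is a two-dimensional form of Bartnik's quasi-spherical equation [Ba]. No result of [O] is assumed.

## 3. The twisting theorem

Let $I$ be an open interval. Suppose that on $I\times\mathbb T$, with coordinates $(r,\tau)$, we are given:

- a map $\gamma$ to $\mathbb R^4$ with $\gamma_\tau,\gamma_{\tau\tau}$ everywhere linearly independent;
- a unit section $\nu$ of the plane bundle $\mathcal B=\{\gamma_\tau,\gamma_{\tau\tau}\}^\perp$;
- a metric $g=|d\gamma|^2+A^2dr^2$, where $A>0$ is a function;
- a vector field $Z$ whose dual form $\zeta=g(Z,\cdot)$ has $\zeta_2>0$.

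For a function $c(r)$ put
$$g_c=g+2c\,dr\,\zeta+c^2|Z|^2dr^2 .$$
If $Z$ is a Killing field with complete flow $\phi_t$, then $g_c$ is the pullback of $g$ by $x\mapsto\phi_{C(r(x))}(x)$, where $C'=c$. In that case $g_c$ is locally isometric to $g$ wherever it is nondegenerate.

For $\Omega\in\mathfrak{so}(4)$, call a map $h$ *$\Omega$-equivariant* if $h(r,\tau+t)=e^{t\Omega}h(r,\tau)$.

**Theorem 3.** *For every positive continuous function $\varepsilon(r)$ there are $f:I\times\mathbb T\to\mathbb R^4$ and $c:I\to\mathbb R$ with*
$$|df|^2=g_c,\qquad |f-\gamma|+|c|<\varepsilon,$$
*and with the following two properties.*

*(i) If $\gamma$ is an embedding and $\mathcal B$ is transverse to it, then $f$ is an embedding.*

*(ii) Suppose finitely many compact intervals $J\subset I$ are given such that, for $r$ near $J$, the maps $\gamma,\nu$ are $\Omega_J$-equivariant and $A,Z$ are independent of $\tau$. Then $f$ is $\Omega_J$-equivariant for $r\in J$.*

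### 3.1 Scales

After reparametrizing $r$, assume $I=\mathbb R$. Fix a smooth nonincreasing $\chi:[0,1]\to[\frac12,1]$, equal to $1$ near $0$ and to $\frac12$ near $1$.

A *scale* is a smooth even function $\sigma:\mathbb R\to(0,1]$ which on $[0,\infty)$ is a locally finite concatenation of constant pieces and pieces $s\chi((r-r_*)/s)$, $r_*\le r\le r_*+s$. All scales satisfy $|\sigma^{(j)}|\le C_j\sigma^{1-j}$ with the same constants. Any number of successive halvings from the value $s$ fits in an interval of length $2s$. Hence there is a scale below any given positive continuous function.

In this section, constants are locally uniform in $r$ and independent of the scale. "For small $\sigma$" means for all scales below some positive continuous function. Put
$$\rho=\sigma^2,\qquad y(r)=\int_0^r\frac{dr}{\rho}.$$

Introduce a variable $\theta\in\mathbb T$. Write $\langle\cdot\rangle$ for the mean in $\theta$, and $\partial_\theta^{-1}$ for the primitive of mean zero.

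Let $\mathcal S^m$ consist of the functions of $(r,\tau,\theta)$, depending on the scale, that are $O(\sigma^m)$ together with all their derivatives by $\sigma\partial_r,\partial_\tau,\partial_\theta$. Then $\sigma^m\in\mathcal S^m$, $\mathcal S^m\mathcal S^k\subset\mathcal S^{m+k}$ and $\partial_r\mathcal S^m\subset\mathcal S^{m-1}$.

### 3.2 An approximate solution

We seek
$$\Phi=\gamma+\rho F(r,\tau,\theta)+\rho^2\eta(r,\tau),\qquad c=\rho\, b(r),\qquad \langle F\rangle=0,$$
with $U=(F,\eta,b)\in\mathcal S^0$. The substitution $\theta=y(r)$ turns $\partial_r$ into $\partial_r+\rho^{-1}\partial_\theta$. With this rule, the components of $|d\Phi|^2-g_c$ are
$$\begin{aligned}
E_{11}&=|\gamma_r+F_\theta|^2-g_{11}+\mathcal S^1,\\
E_{12}&=\{(F_\theta+(\rho F)_r)\cdot\gamma_\tau+\rho\,\gamma_r\cdot F_\tau\}+\rho\,(F_\theta\cdot F_\tau-b\zeta_2)+\mathcal S^3,\\
E_{22}&=\{2\rho\,\gamma_\tau\cdot F_\tau\}+\rho^2(|F_\tau|^2+2\gamma_\tau\cdot\eta_\tau)+\mathcal S^6 .
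\end{aligned}$$
The terms in braces have mean zero. Therefore
$$\mathcal E(U):=\Big(E_{11},\ E_{12}-\langle E_{12}\rangle,\ \frac{E_{22}-\langle E_{22}\rangle}{\rho},\ \frac{\langle E_{12}\rangle}{\rho},\ \frac{\langle E_{22}\rangle}{\rho^2}\Big)=\mathcal E_0(U)+\sigma\mathcal E_1(U),\tag{1}$$
where
$$\mathcal E_0=\Big(|\gamma_r+F_\theta|^2-g_{11},\ \ \gamma_\tau\cdot F_\theta,\ \ 2\gamma_\tau\cdot F_\tau,\ \ \langle F_\theta\cdot F_\tau\rangle-b\zeta_2,\ \ \langle|F_\tau|^2\rangle+2\gamma_\tau\cdot\eta_\tau\Big).\tag{2}$$
The remainder $\mathcal E_1$ is built from $U$ by products, means and the derivatives $\sigma\partial_r,\partial_\tau,\partial_\theta$, with coefficients in $\mathcal S^0$.

We use two elementary facts. First, for any $h(r,\tau)$ the problem
$$A^2\psi_\tau-b\,\zeta_2=h,\qquad \oint\psi\,d\tau=0\tag{3}$$
has a unique solution $\psi(r,\tau)$, $b(r)$, because $\oint\zeta_2A^{-2}d\tau>0$. Second, let $N\in\mathcal B^\perp$ be defined by $N\cdot\gamma_\tau=0$ and $N\cdot\gamma_{\tau\tau}=1$. Then
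$$\gamma_\tau\cdot(hN)_\tau=-h.\tag{4}$$

**Leading term.** Orient $\mathcal B$ using $(\gamma_\tau,\gamma_{\tau\tau})$, and identify it with $\mathbb C$ using $\nu$. Let $\mu$ be the orthogonal projection of $\gamma_r$ to $\mathcal B$, and put
$$R=\sqrt{|\mu|^2+A^2},\qquad \hat v=R\,\frac{Re^{i\theta}+\mu}{R+\bar\mu e^{i\theta}} .$$
Then $|\hat v|=R$ and $\hat v_\theta\ne0$. The mean value property gives $\langle\hat v\rangle=\mu$. So $\hat F=\partial_\theta^{-1}(\hat v-\mu)$ satisfies $\langle|\hat F_\theta|^2\rangle=A^2$.

Set $F^0=\hat F(r,\tau,\theta+\psi(r,\tau))$ and $v=\mu+F^0_\theta$. Since $F^0\in\mathcal B$ and $|v|=R$, the first three components of (2) vanish. The fourth equals $\langle\hat F_\theta\cdot\hat F_\tau\rangle+A^2\psi_\tau-b\zeta_2$, and we make it vanish by (3). We make the fifth vanish by (4). This gives $U^0$, independent of $\sigma$, with $\mathcal E_0(U^0)=0$.

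**Higher terms.** Let $\mathcal L$ be the linearization of $\mathcal E_0$ at $U^0$. Consider $\mathcal L\dot U=(h^1,\dots,h^5)$, where $h^2,h^3$ have mean zero and $h^4,h^5$ are independent of $\theta$. We solve it in four steps.

1. The second and third equations determine the $\mathcal B^\perp$ part of $\dot F$:
$$\dot F\cdot\gamma_\tau=\partial_\theta^{-1}h^2,\qquad \dot F\cdot\gamma_{\tau\tau}=(\dot F\cdot\gamma_\tau)_\tau-\tfrac12h^3 .$$
2. The first equation becomes $v\cdot\xi=\varphi$, where $\varphi$ is known and $\xi$ is the $\mathcal B$ part of $\dot F_\theta$. Take $\xi=\varphi v/R^2+(\kappa\cdot iv)\,iv$. A unique $\kappa(r,\tau)\in\mathcal B$ makes $\langle\xi\rangle=0$, because $\langle iv\otimes iv\rangle$ is positive definite.
3. Adding $\dot\psi(r,\tau)F^0_\theta$ to $\dot F$ leaves the first three equations unchanged and adds $A^2\dot\psi_\tau$ to the fourth. Solve the fourth by (3).
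4. Solve the fifth by (4).

This right inverse preserves each $\mathcal S^m$. Suppose $m\ge1$, $U-U^0\in\mathcal S^1$ and $\dot U\in\mathcal S^m$. Then (1) gives
$$\mathcal E(U+\dot U)-\mathcal E(U)-\mathcal L\dot U\in\mathcal S^{m+1}.$$
By induction, for any prescribed $m$ there is $U\in U^0+\mathcal S^1$ with all $E_{ij}\in\mathcal S^m$. We take $m=141$, and let $f_*,c_*$ be the result of substituting $\theta=y(r)$.

The operator $\partial_y=\partial_\theta+\rho\partial_r$ preserves each $\mathcal S^m$. Hence the error is $O(\sigma^{141})$ with all its $(y,\tau)$-derivatives. In the same sense $(f_*)_{r\tau}=O(1)$, and
$$\big((f_*)_r,\ (f_*)_\tau,\ \rho(f_*)_{rr},\ (f_*)_{\tau\tau}\big)=(\gamma_r-\mu+v,\ \gamma_\tau,\ v_\theta,\ \gamma_{\tau\tau})+O(\sigma).\tag{5}$$
The four vectors on the right form a basis, because $\gamma_r-\mu\in\mathcal B^\perp$ and $v,v_\theta$ span $\mathcal B$.

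### 3.3 The linearized equation

Write $f=f_*+\rho u^1$ and $c=c_*+\rho u^2$, where $u=(u^1(y,\tau),u^2(y))$. Let $P(u)$ denote the three components of $|df|^2-g_c$ with respect to $dr,d\tau$. In the variables $(y,\tau)$ this is a first-order operator of degree two. Its coefficients are $O(1)$ with all derivatives. Let $Q$ be its quadratic part.

Fix $l\in\mathbb Z$ and work on the cell $|y-l|\le3$. Let $\|\cdot\|_k$ be the $C^k$ norm in $(y,\tau)$ on this cell, and let $\lambda$ be the maximum of $1/\rho$ there. Since $\partial_y\log\rho=O(\sigma)$, the function $\rho$ is comparable to $1/\lambda$ on the cell.

**Lemma 4.** *For small $\sigma$, and $\|u\|_4$ below a constant independent of $\sigma$, the derivative $P'(u)$ has a right inverse $\mathcal R_u$ that is local in $y$ and satisfies*
$$\|\mathcal R_uh\|_k\le C_k\lambda\,\big(\|h\|_{k+1}+\|u\|_{k+4}\|h\|_1\big).\tag{6}$$

*Proof.* By (5), the vectors $f_r,f_\tau,\rho f_{rr},f_{\tau\tau}$ form a basis with bounded inverse. So
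$$f_{r\tau}=\alpha f_{rr}+\beta f_{\tau\tau}+pf_r+qf_\tau,$$
where $\alpha/\rho,\beta,p,q$ are smooth functions of $(y,\tau)$ and the 2-jet of $u$, bounded with all derivatives. In particular $\alpha=O(\rho)$, and $\alpha_r=\alpha_y/\rho$ is a function of the same kind of the 3-jet.

Let $(\xi,\dot c)$ be a variation of $(f,c)$. Put $X=f_r\cdot\xi$, $Y=f_\tau\cdot\xi$ and $\hat h=h+\dot c\,\partial_cg_c$. The linearized equations are
$$f_{rr}\cdot\xi=X_r-\tfrac12\hat h_{11},\qquad f_{\tau\tau}\cdot\xi=Y_\tau-\tfrac12\hat h_{22},\qquad X_\tau+Y_r-2f_{r\tau}\cdot\xi=\hat h_{12}.\tag{7}$$
For any $X,Y,\dot c$, the first two equations and the definitions of $X,Y$ determine $\xi$. Choose $Y=2\alpha X$. Then $X_r$ cancels from the third equation, which becomes
$$(1-4\alpha\beta)X_\tau+(2\alpha_r-4\beta\alpha_\tau-2p-4\alpha q)X=\hat h_{12}-\alpha\hat h_{11}-\beta\hat h_{22}.$$
We have $(\partial_cg_c)_{12}=\zeta_2$ and $(\partial_cg_c)_{22}=0$. After adding a normalization, the problem on each circle $y=\text{const}$ therefore has the form
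$$X_\tau+aX-d\,\dot c=\varphi,\qquad \oint X\,d\tau=0.\tag{8}$$
Here $a=O(1)$, $d=\zeta_2+O(\rho)>0$, and $\varphi$ is a linear combination of the $h_{ij}$ with bounded coefficients.

A solution $X$ vanishes at some $\tau_0$. Multiply (8) by $\exp\int_{\tau_0}^\tau a$ and integrate from $\tau_0$ to $\tau_0+2\pi$. This gives $|\dot c|\le C\sup|\varphi|$, and then $\sup|X|\le C\sup|\varphi|$. Problem (8) is Fredholm of index zero, so it is uniquely solvable, and its solution is smooth in $y$.

Differentiate (8) and apply this bound inductively, with the usual interpolation, product and composition inequalities. We obtain
$$\|X\|_k+\|\dot c\|_k\le C_k\big(\|h\|_k+\|u\|_{k+3}\|h\|_0\big).$$
Since $\rho f_{rr}\cdot\xi=X_y-\rho\hat h_{11}/2$, recovering $\xi$ from (7) costs one derivative and no power of $\rho$. Finally $\mathcal R_uh=(\xi,\dot c)/\rho$, which gives (6). ∎

### 3.4 Exact correction

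**Lemma 5.** *Let $\ell\ge4$, $M=\ell+14$ and $K=2M+20$, and let $\sigma$ be small. Suppose $u_0$ and $e$ are smooth on the cell, $e$ is supported in $|y-l|\le\frac23$, and*
$$\|u_0\|_K\le\lambda^{-1},\qquad \|e\|_K\le\lambda^{-M}.$$
*Then there is a smooth $u$ with $P(u)=P(u_0)-e$, such that $\|u-u_0\|_\ell\le\lambda^{-2}$ and $u-u_0$ is supported in $|y-l|\le\frac34$.*

*Proof.* Let $\Pi_t$ be convolution in $(y,\tau)$ with a rescaled smooth kernel of radius $1/t$, with integral $1$ and vanishing moments of orders $1,\dots,K$. Then
$$\|\Pi_tw\|_{k+j}\le C_{k,j}t^j\|w\|_k,\qquad \|w-\Pi_tw\|_2\le Ct^{6-K}\|w\|_{K-4}.$$
Put $t_j=\lambda^{(3/2)^j}$ and define
$$e_j=P(u_j)-P(u_0)+e,\qquad w_j=\mathcal R_{u_j}e_j,\qquad u_{j+1}=u_j-\Pi_{t_j}w_j .$$
Supports grow by at most $\sum1/t_j<\frac1{12}$, and
$$e_{j+1}=P'(u_j)(w_j-\Pi_{t_j}w_j)+Q(\Pi_{t_j}w_j).$$

Let $B_{j,k}=1+\|u_0\|_k+\|e\|_k+\|u_j\|_k$. We prove by induction that
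$$\|e_j\|_1\le t_j^{-M},\qquad B_{j,K}\le t_j^{12},\qquad \|u_j-u_0\|_\ell\le\lambda^{-2}.$$
These hold for $j=0$. Given them up to $j$, estimate (6) yields $\|w_j\|_0\le Ct_j^{1-M}$ and $\|w_j\|_{k-4}\le C_kt_jB_{j,k}$ for all $k\ge4$. Consequently
$$\|u_{j+1}-u_j\|_k\le C_kt_j^5B_{j,k},\qquad \|u_{j+1}-u_j\|_\ell\le Ct_j^{-13},\qquad \|e_{j+1}\|_1\le C\big(t_j^{19-K}+t_j^{6-2M}\big).$$
For large $\lambda$ these inequalities close the induction.

For each fixed $k$ we have $B_{j+1,k}\le t_j^6B_{j,k}$ once $j$ is large. So $B_{j,k}/t_j^{12}$ is bounded in $j$. As $j\to\infty$, the increments $u_{j+1}-u_j$ are therefore $O(t_j^{17})$ in $C^{3k}$ and $O(t_j^{-17})$ in $C^0$. By interpolation they are $O(t_j^{-17/3})$ in $C^k$. Hence $u_j$ converges in $C^\infty$, and $e_j\to0$. ∎

*Proof of Theorem 3.* Take a partition of unity $\chi_l(y)=\chi_0(y-l)$, with $\chi_0$ supported in $|y|\le\frac23$.

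First apply Lemma 5 for every even $l$, with $\ell=56$, $u_0=0$ and $e=\chi_lP(0)$. Here $M=70$, and $\|e\|_K=O(\sigma^{141})\le\lambda^{-70}$ for small $\sigma$. The corrections have disjoint supports. Let $u_0$ be their sum.

Then apply Lemma 5 for every odd $l$, with $\ell=4$ (so $K=56$), this $u_0$, and $e=\chi_lP(0)$. The new corrections again have disjoint supports. We obtain a smooth $u$ with $P(u)=0$ and $\|u\|_4=O(\rho^2)$ on every cell. Thus $|df|^2=g_c$, and
$$|f-\gamma|+|c|=O(\sigma),\qquad df=d\gamma+(v-\mu)\,dr+O(\sigma).$$

For (i), let $\pi$ be the projection onto $I\times\mathbb T$ of a tubular neighbourhood of $\gamma$ whose fibres lie in the affine planes $\gamma+\mathcal B$. Along $\gamma$, the differential $d\pi$ annihilates $v-\mu\in\mathcal B$. So $\pi\circ f-\mathrm{id}$ is $O(\sigma)$ together with its first derivatives. Diffeomorphisms are open in the strong $C^1$ topology [Hir, Ch. 2]. Hence $\pi\circ f$ is a diffeomorphism for small $\sigma$, and $f$ is an embedding.

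For (ii), every operation above commutes with translations of $\tau$ and rotations of $\mathbb R^4$. Every operation is also local in $r$, except smoothing. The total range of smoothing is less than $1$ in $y$, hence $O(\rho)$ in $r$. So equivariance holds on each $J$ for small $\sigma$. ∎

## 4. Proof of Theorem 2

On an interval of values of $r$, call a map to $\mathbb C^n$ *standard*, with nonzero integer frequencies $k_j$, if it has the form
$$\Big(\frac{e^{r+i(k_1\tau_1+\alpha_1)}}{|k_1|},\dots,\frac{e^{r+i(k_{n-1}\tau_{n-1}+\alpha_{n-1})}}{|k_{n-1}|},\ w(r)\Big),\qquad |w'|^2=1-\sum_j\frac{e^{2r}}{k_j^2}>0,$$
with constants $\alpha_j$. Such a map is isometric; it is Schur's classical pseudosphere with its axis bent into a plane curve. It cannot be continued for all $r$ unless the frequencies grow. We increase them one at a time, each time borrowing the last factor $\mathbb C$.

**Changing $k=k_j$ to $-3k$.** Assume $k>0$; otherwise replace $\tau_j$ by $-\tau_j$. On an interval $I$, choose a path $(a_1,a_2,a_3)(r)$ in the nonnegative part of the unit sphere. It goes from $(1,0,0)$ to $(0,1,0)$ with $a_3=0$, and then to $(0,0,1)$ with $a_1=0$. It rests at each of these three points for an interval. Put
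$$\gamma=\frac{e^r}{k}\Big(a_1e^{ik\tau}+\frac{a_3}{3}e^{-3ik\tau},\ \frac{a_2}{2}e^{2ik\tau}\Big),\qquad g=\Big(1-\sum_{i\ne j}\frac{e^{2r}}{k_i^2}\Big)dr^2+e^{2r}d\tau^2 .$$
Then $|d\gamma|^2=|\gamma_r|^2dr^2+e^{2r}d\tau^2$. Hence $g=|d\gamma|^2+A^2dr^2$ with $A>0$, provided all the $e^r/|k_i|$ are small enough on $I$.

Each circle of $\gamma$ has the form $(ae^{ip\tau},be^{iq\tau})$, with $a,b\ge0$ not both zero. Its first two derivatives are independent. The plane $\mathcal B$ has the orthonormal basis $n_1,n_2$ obtained by normalizing
$$(-q^2be^{ip\tau},\ p^2ae^{iq\tau}),\qquad i(-qbe^{ip\tau},\ pae^{iq\tau}).\tag{9}$$
We define $\nu$ on the two halves of the path.

- On the first half, $(p,q)=(k,2k)$. Take $\nu=n_1\cos2k\tau-n_2\sin2k\tau$. It goes from $(0,1)$ to $(-e^{-ik\tau},0)$.
- On the second half, $(p,q)=(-3k,2k)$. Take $\nu=n_1\cos2k\tau+n_2\sin2k\tau$. It starts at $(-e^{-ik\tau},0)$. At the end $n_1=(0,e^{2ik\tau})$ and $n_2=-in_1$, so $\nu=(0,1)$.

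Thus $\nu$ is smooth. Near each end of $I$, both $\gamma$ and $\nu$ are equivariant under rotations of the first factor alone.

Apply Theorem 3 with $Z=\partial_\tau$, and put $\tau_j=\tau+\int c\,dr$. In the coordinates $(r,\tau_j)$ we get an isometric immersion $f$ of $g$ in $\mathbb C^2$. On an interval near the left end it has the form $(z(r)e^{ik\tau_j},w(r))$. Isometry forces $|z|=e^r/k$ with $\arg z$ constant. The same holds near the right end with frequency $-3k$. On both intervals $|w|$ is as small as we wish.

Place $f$ in the $j$th and $n$th factors of $\mathbb C^n$, and keep the other coordinates standard. This immerses a slab of $\mathbb H^n$ isometrically. The immersion is standard near both boundaries, and $k_j$ has been replaced by $-3k_j$.

**Assembly.** Start with all frequencies equal to a large integer $k_0$. For $m=0,1,2,\dots$ and $j=1,\dots,n-1$, change $k_j$ within the interval
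$$m+\frac{2j-1}{2n}<r<m+\frac{2j}{2n},$$
always using a translate of the same path $(a_1,a_2,a_3)$.

On $[m,m+1]$ we have $|k_i|\ge3^mk_0$. Hence $e^r/|k_i|\le e/k_0$ for all $r$, and $|\gamma|+|\gamma_r|\le C_n/k_0$ in every slab. So one large $k_0$ works for all the changes.

It remains to fill the gaps between the slabs, and the initial half-line, with standard maps. The phases $\alpha_j$ are matched successively by constant rotations. The ends of $w$ lie in an arbitrarily small disc, while the length of $w$ required across each gap is at least $1/(4n)$. Two germs of regular curves in a disc can be joined inside it by a regular curve of any length exceeding the diameter. Choose such a curve and traverse it with the prescribed speed. On the initial half-line use a curve of infinite length in the disc.

The resulting map is isometric, periodic in each $\tau_j$, and has arbitrarily small image. ∎

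## 5. Proof of Theorem 1

Write $\mathbb R^4=\mathbb C^2$ and $L(z,w)=|z|+|w|$. We build a short immersion of the punctured hyperbolic plane, separate its sheets, apply Theorem 3, and fill in the centre.

### 5.1 A short immersion

We construct integers $N_0=1,\ N_1=2,\ N_2,\dots$, each properly dividing the next, and a regular curve $(a,b)$ issuing from the origin. The curve consists of consecutive pieces $I_0,J_1,I_1,J_2,\dots$. The open arcs $I_k$ lie in the quadrant $a,b>0$. The closed segments $J_k$ lie alternately on the $b$-axis and the $a$-axis.

Attach frequencies $(p,q)=(N_0,N_1),(N_2,N_1),(N_2,N_3),\dots$ to $I_0,I_1,I_2,\dots$. A frequency changes only inside a segment on which its amplitude vanishes. Put $G^2=p^2a^2+q^2b^2$. This function will increase along the curve, and we parametrize by $\sinh r=G$. Then
$$\gamma_0=(ae^{ip\tau},be^{iq\tau}),\qquad |d\gamma_0|^2=s^2dr^2+\sinh^2r\,d\tau^2,\qquad s^2=\frac{(1+G^2)|X|^2}{dG(X)^2},$$
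where $X=(X^1,X^2)$ is tangent to the curve.

Call a direction $X$ *admissible* if $dG(X)>0$, $s<1$ and $X^1+X^2>0$. Admissible directions form an open convex cone, and so do those with $s^2<\frac34$. We may therefore construct the curve with corners and round them afterwards. We keep $a+b<\frac1{10}$ throughout.

**The arc $I_0$.** For small $r$ put
$$x=\sinh^2r,\qquad Y=\frac x2-\frac{x^2}4+\frac{x^3}4,\qquad a=\sqrt{x(1-Y)},\qquad b=\tfrac12\sqrt{xY}.$$
With primes denoting $d/dx$,
$$s^2=(1+x)\Big[\frac{(1-(xY)')^2}{1-Y}+\frac{((xY)')^2}{4Y}\Big]=(1+x)\Big[1-x+x^2-\frac{43}{32}x^3+O(x^4)\Big].$$
So $1-s^2=\frac{11}{32}x^3+O(x^4)$, and this arc is admissible for small $r>0$.

Stop at a small value $a=a_0$ and follow the vector field $X=(a,4b)$. It is admissible exactly when $12b^2>G^4$. This holds initially, since $b^2\sim G^4/8$. Along the flow $b/G$ increases, and the derivative of $\log(b/G^2)$ is $2-24b^2/G^2$. So $b/G^2$ increases until $12b^2=G^2$, and afterwards $12b^2\ge G^2>G^4$. The flow therefore stays admissible. It reaches $a=b$ at a point of size $O(a_0^{2/3})$.

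From there go in the direction $X=(-1,2)$ to the $b$-axis. Here $dG(X)=(8b-a)/G\ge7/\sqrt5$, so $s^2\le\frac{25}{49}(1+G^2)<1$. The whole arc is arbitrarily small when $a_0$ is small.

**The pieces $J_k$ and $I_k$, $k\ge1$.** After interchanging the coordinates if necessary, we are at a point $(a,0)$ with $p=N_k\ge2$. Choose a large multiple $q=N_{k+1}\ge8p$ of $p$, and make three moves.

1. Go a short distance in the direction $(1,0)$. Here $s^2\le p^{-2}+\frac1{100}$.
2. Go in the direction $(1,1)$ until $qb=pa$. Here $dG(X)\ge p$ and $G^2\le p^2/50$, so $s^2\le2p^{-2}+\frac1{25}$. The sum $a+b$ increases by at most $p/(5q)$.
3. Go in the direction $(-1,1+\epsilon)$, with $0<\epsilon\le1$, until $a=0$. Here $qb\ge pa$, so $dG(X)\ge(q-p)/\sqrt2\ge q/2$ and $G^2\le q^2/50$. Thus $s^2\le20q^{-2}+\frac25$.

In all three cases $s^2<\frac34$. The total increase of $a+b$ during these moves can be made as small as we like.

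Choose these increases to be summable. Then $r$ ranges over $(0,\infty)$, because $N_k\to\infty$. The function $L\circ\gamma_0=a+b$ increases strictly from $0$ to an arbitrarily small limit $R_\infty$. The speed $s$ is less than $1$, and is bounded away from $1$ outside any neighbourhood of $r=0$. From now on $I_k$ and $J_k$ denote the corresponding intervals of $r$.

### 5.2 Separating the sheets

Write $\tau\sim_k\tau'$ if $N_k(\tau-\tau')\in2\pi\mathbb Z$. Call an object *$k$-periodic* if it takes equal values at such pairs. On $I_k\times\mathbb T$, the map $\gamma_0$ induces an embedding of the quotient by $\sim_k$.

Choose small disjoint open intervals $J_k^+\supset J_k$ on whose closures the amplitude of frequency $N_k$ is positive with positive derivative. Let $\mathbb C_k$ be the other coordinate plane. It is transverse to $\gamma_0$ over $J_k^+$. Fix $0<r_3<\inf J_1^+$.

Choose a plane bundle $\mathcal N$ transverse to $\gamma_0$, equal to $\mathbb C_k$ over $J_k^+$ and $k$-periodic over $I_k$. It exists because the complements of a plane form an affine space, so we can interpolate with the Euclidean normal planes using cutoffs in $r$.

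Let $\xi_k$ be the unit section of $\mathcal N$ equal to $e^{iN_{k-1}\tau}\in\mathbb C_k$ over $J_k^+$, extended along the lines $\tau=\text{const}$ by parallel transport in $\mathcal N$. It is $(k-1)$-periodic for $r>\inf I_{k-1}$. For $r>\inf J_k^+$ the bundle $\mathcal N$ is $k$-periodic, and transport preserves distances. Hence, for such $r$,
$$|\xi_k(r,\tau)-\xi_k(r,\tau')|\ge1/N_k\quad\text{if }\tau\sim_k\tau'\text{ and }\tau\not\sim_{k-1}\tau' .$$

Choose constants $m_k>2N_k\sum_{j<k}m_j$. Choose cutoffs $0\le\chi_k(r)\le1$ that vanish for $r\le\max(r_3,\inf I_{k-1})$ and equal $1$ for $r\ge\inf J_k^+$. Let $\xi=\sum_{k\ge1}m_k\chi_k\xi_k$, a locally finite sum.

**Claim.** *If $r>\inf J_k^+$, $\tau\sim_k\tau'$, $\tau\neq\tau'$ and $t\ge0$, then $\xi+t\xi_k$ takes different values at $(r,\tau)$ and $(r,\tau')$.*

Let $j$ be least with $\tau\sim_j\tau'$, so $1\le j\le k$. The terms of index greater than $j$ agree at the two points. The term of index $j$ differs by at least $m_j/N_j$. The earlier terms differ by at most $2\sum_{i<j}m_i$ in total. This proves the claim.

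Put $\gamma=\gamma_0+\delta(r)\xi$, with $\delta>0$. Using a partition of unity, we can choose $\delta$ so that $\gamma$ lies in any given strong $C^3$ neighbourhood of $\gamma_0$. For such small $\delta$ the map $\gamma$ is an immersion. It is injective for the following three reasons.

- Over $J_k^+$, the coordinate of frequency $N_k$ is unchanged. It determines $r$ and the class of $\tau$ under $\sim_k$. The $\mathbb C_k$ coordinate of $\gamma_0$ is either $k$-periodic or a nonnegative multiple of $\xi_k$. The claim gives injectivity there.
- Over a compact subinterval of $I_k$, use a tubular neighbourhood of the embedded quotient, with fibres in $\mathcal N$. Two points with the same image have $r=r'$, $\tau\sim_k\tau'$ and equal values of $\xi$. Hence $\tau=\tau'$.
- These intervals give a locally finite open cover of $(0,\infty)$. Since $L\circ\gamma_0$ is strictly increasing, for small $\delta$ two points with the same image lie over a common member of the cover.

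We also arrange that $0<L\circ\gamma<R_\infty$ and that $L\circ\gamma\to R_\infty$ as $r\to\infty$. Then $\gamma$ is proper as a map to $\{0<L<R_\infty\}$, so it is an embedding.

### 5.3 Restoring curvature $-1$

Reparametrize the circles, without change for $r\le r_3$, so that the curves $\tau=\text{const}$ are their orthogonal trajectories. Then
$$|d\gamma|^2=\tilde s^2dr^2+H^2d\tau^2 .$$
The functions $\tilde s$, $H_r/H$ and $H_{rr}/H$ are local invariants of the induced metric and the function $r$. They depend continuously on the 3-jet of $\gamma$. For $\gamma_0$ they equal $s$, $\coth r$ and $1$. So for some $\epsilon_0\in(0,1)$ and small $\delta$,
$$H_r>0,\qquad |H_{rr}/H-1|\le\epsilon_0,\qquad \tilde s^2<1-\epsilon_0\qquad(r\ge r_3).$$

The metric $g=V^2dr^2+H^2d\tau^2$ has curvature $-1$ exactly when $(H_r/V)_r+(V_\tau/H)_\tau=VH$, that is, when
$$\frac{H_r}{H}V_r=\frac{V^2}{H}\Big(\frac{V_\tau}{H}\Big)_\tau+\frac{H_{rr}}{H}V-V^3.\tag{10}$$
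This is a forward parabolic equation on the circle, and $V=1$ solves it for $r\le r_3$. Continue this solution. The maximum principle gives $1-\epsilon_0\le V^2\le1+\epsilon_0$. So (10) stays uniformly parabolic, with bounded coefficients, on compact intervals. The Krylov–Safonov and Schauder estimates [Li] then give a smooth solution for all $r$.

Adding the origin, we obtain a complete metric of curvature $-1$ on the plane, that is, a copy of $\mathbb H^2$. For $r>0$ we have $g=|d\gamma|^2+A^2dr^2$ with $A^2=V^2-\tilde s^2>0$.

We check the remaining hypotheses of Theorem 3.

- We have $\gamma_r\cdot\gamma_\tau=0$ and $\gamma_r\cdot\gamma_{\tau\tau}=-HH_r\neq0$. So $\gamma_\tau,\gamma_{\tau\tau}$ are independent, and $\mathcal B$ is transverse to $\gamma$.
- Let $\nu$ be the vector $n_1$ of (9) for $r\le r_3$, and extend it to a unit section of $\mathcal B$ over the cylinder.
- Let $Z$ be the Killing field of rotations about the origin, equal to $\partial_\tau$ for $r\le r_3$. We have $\operatorname{Hess}r(\partial_\tau,\partial_\tau)=HH_r/V^2>0$. Along a geodesic ray from the origin, every critical point of $r$ would thus be a strict minimum, so there is none. Hence $\partial_\tau$ is never radial, and $g(Z,\partial_\tau)>0$ everywhere.

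Choose $0<r_1<r_2<r_3$ with $4\sinh r_1<\inf_{r\ge r_2}L\circ\gamma$. Theorem 3 gives an embedding $f$ of $(0,\infty)\times\mathbb T$ with $|df|^2=g_c$. On $J=[r_1/2,r_2]$ it is equivariant with frequencies $(1,2)$. Taking $\varepsilon$ small, we also have
$$g_c\ge\tfrac14g,\qquad L\circ f<R_\infty,\qquad \lim_{r\to\infty}L\circ f=R_\infty,\qquad L\circ f>2\sinh r_1\ \text{ for }r\ge r_2.\tag{11}$$
In particular $g_c$ has curvature $-1$ and is complete at infinity.

### 5.4 Filling in the centre

Replace $\tau$ by $\tau+\int c\,dr$. Then $f$ induces $dr^2+G^2d\tau^2$ on $J$, where $G=\sinh r$. A map
$$\big(ae^{i(\tau+\alpha_1)},\ be^{i(2\tau+\alpha_2)}\big),$$
with $a,b>0$ and $\alpha_1,\alpha_2$ functions of $r$, induces this metric exactly when, for some function $\omega(r)$,
$$a^2+4b^2=G^2,\qquad (a\alpha_1',\,b\alpha_2')=\frac{\omega}{G}(-2b,\,a),\qquad a'^2+b'^2+\omega^2=1.\tag{12}$$
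After eliminating $a$, the quantity $s^2=a'^2+b'^2$ is a quadratic polynomial in $b'$ with positive leading coefficient.

Let $\tilde b,\tilde\omega$ be the data of $f$ on $J$, and let $b$ be the profile from §5.1. By our choice of $\varepsilon$, we may take $\tilde b$ as close to $b$ in $C^0$ as we wish.

The function $\tilde\omega$ cannot vanish identically on $(r_1/2,r_1)$. If it did, $\tilde b'$ would follow one of the two roots of $s^2=1$, while $b'$ lies strictly between these roots. Then $\tilde b'-b'$ would have a fixed sign and be bounded away from zero, contradicting $C^0$ closeness. Choose $r_*\in(r_1/2,r_1)$ with $\tilde\omega(r_*)\ne0$.

Add to $b$ a small multiple of a fixed cutoff that vanishes near $0$ and equals $1$ on $J$, so that $b(r_*)=\tilde b(r_*)$. This preserves $s<1$. Follow $b$ up to $r_*$ and $\tilde b$ afterwards. Round the corner, keeping $s<1$ near it by convexity. Up to and near $r_*$, put $\omega=\pm\sqrt{1-s^2}$ with the sign of $\tilde\omega(r_*)$. Integrate (12) backwards to obtain $\alpha_1,\alpha_2$. This gives an isometric map $\hat f$ that equals $f$ for $r\ge r_1$.

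Near $r=0$, the formulas of §5.1 show that $a/G$, $b/G^2$ and $\omega/G^3$ are nonvanishing analytic functions of $x=G^2$. By (12), $\alpha_1'$ and $\alpha_2'$ are odd analytic functions of $r$. Hence
$$\hat f=\big(h_1(x)\,Ge^{i\tau},\ h_2(x)\,(Ge^{i\tau})^2\big)$$
with $h_1,h_2$ analytic. So $\hat f$ extends smoothly and isometrically over the origin. Its induced metric on the plane is complete with curvature $-1$, so the domain is $\mathbb H^2$.

It remains to check injectivity.

- On $r\ge r_1$, the map $\hat f=f$ is injective.
- On $r\le r_2$, the identity $|z|^2+4|w|^2=\sinh^2r$ determines $r$. For $r>0$, the coordinate $z\neq0$ then determines $\tau$.
- On $r\le r_1$ we have $L\circ\hat f\le2\sinh r_1$. By (11), this part does not meet the part $r\ge r_2$.

Thus $\hat f$ is injective. By (11) it is proper as a map to the convex open set $\{L<R_\infty\}$, where $R_\infty$ is arbitrarily small. It is therefore an embedding, with closed image in that set. ∎
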